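# From the torus gauge to strong ergodicity on character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ and $G$ a compact connected semisimple Lie group. We apply a torus gauge along curves, analogous to the gauge used in Hahn's simplicial Chern–Simons theory, to the action of the mapping class group on the moduli space of flat $G$-connections. We prove that every infinite normal subgroup acts ergodically, and even strongly ergodically, on every component. We also prove that the full group acts with a spectral gap if $G=SU(2)$, and for general $G$ if $g$ exceeds the dimension of each simple factor.

## 1 Introduction

Our goal is to decide which normal subgroups of the mapping class group $\Gamma$ of $\Sigma$ act ergodically on the components of $\mathrm{Hom}(\pi_1\Sigma,G)/G$.

Ergodicity of $\Gamma$ itself is due to Goldman [Go3] for $G=SU(2)$ and to Pickrell and Xia [PX] in general. Funar and Marché [FM] treated the Johnson kernel for $SU(2)$, and Bouilly [Bo] treated the Torelli group for semisimple $G$. These subgroups contain Dehn twists or bounding pair maps, on which the proofs rely. A general normal subgroup contains neither. For such subgroups Marché and Wolff [MW] proved, when $G=SU(2)$, that almost every orbit is dense, and they left ergodicity open. To our knowledge it has remained open, even for $SU(2)$.

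Theorem 2.1 below settles this question for all $g\ge 2$ and all semisimple $G$, with the stronger conclusion of strong ergodicity. Theorem 2.2 gives a spectral gap for $\Gamma$, including on the singular moduli space for $SU(2)$. It does not cover groups of higher rank in small genus, cf. Sec. 6.

Part of the method parallels Hahn's evaluation [Ha] of Wilson loop observables in the torus gauge of Blau and Thompson [BT]. There the holonomy along a circle is moved into a maximal torus. The modes transverse to the torus are removed, which is possible because $1-\exp(\mathrm{ad}\,b)$ is invertible on them. Each Wilson loop then becomes a finite sum over weights. We carry out analogous steps along simple closed curves in $\Sigma$. Removing the transverse modes turns a Dehn twist into a shear, and the sum over weights shows that one orbit of curves under a normal subgroup detects all tangent directions. No theorem of [Ha] is needed.

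Sec. 2 introduces the torus gauge along a curve and states the two theorems. Sec. 3 contains two propositions on invariant measures. Theorems 2.1 and 2.2 are proven in Secs. 4 and 5, and Sec. 6 discusses what is left open. The Appendix lists the results (A1)–(A8) which we quote from the literature.

## 2 The basic setup

### 2.1 Basic spaces

We fix a maximal torus $T\subset G$ with Lie algebra $\mathfrak t$ and Weyl group $W$, and an invariant scalar product on the Lie algebra $\mathfrak g$. We write $\pi=\pi_1\Sigma$, with standard generators $a_1,b_1,\dots,a_g,b_g$.

Let $R$ be a connected component of $\mathrm{Hom}(\pi,G)$, and let $R^\circ\subset R$ consist of the representations whose centralizer is the center of $G$. Set
$$X:=R/G,\qquad X^\circ:=R^\circ/G .$$
For $\rho\in R$ let $H^1(\rho):=H^1(\pi,\mathfrak g_{\mathrm{Ad}\rho})$. For $u\in H^1(\rho)$ let $\|u\|$ be the least Euclidean norm of the tuple of values on the generators, taken over all cocycles representing $u$. The cup product gives a symplectic form $\omega$ on $H^1(\rho)$, and
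$$|\omega(u,u')|\le C\|u\|\,\|u'\| \tag{2.1}$$
with $C$ independent of $\rho$.

The space $X^\circ$ is a connected symplectic manifold with tangent spaces $H^1(\rho)$, cf. (A1). Its normalized volume $\mu$ is the Atiyah–Bott–Goldman measure on $X$.

**Convention 1.** "Curve" means the isotopy class of an essential simple closed curve. "Almost every $\rho$" refers to the $G$-invariant lift of $\mu$ to $R$.

### 2.2 The torus gauge along a curve

Let $\alpha$ be a curve, represented by $a\in\pi$. Let $\rho$ be a homomorphism from $\pi$ to any group, and let $t$ commute with $\rho(a)$. We denote by $\rho^t$ the representation obtained by cutting along $\alpha$ and regluing with $t$:

- if $\alpha$ is nonseparating, the image of the stable letter is multiplied by $t$;
- if $\alpha$ is separating, one side is conjugated by $t$.

With a suitable sign convention, the $k$-th power of the Dehn twist $D_\alpha$ acts by $\rho\mapsto\rho^{t}$ with $t=\rho(a)^k$.

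Now let $\rho\in R$, and let $\mathfrak g^a$ be the fixed space of $\mathrm{Ad}\rho(a)$. For $u\in H^1(\rho)$ let $p_\alpha(u)$ be the orthogonal projection of $u(a)$ to $\mathfrak g^a$. It does not depend on the cocycle chosen, and its norm depends only on $\alpha$ and $u$. Since $1-\mathrm{Ad}\rho(a)$ is invertible on $(\mathfrak g^a)^\perp$, we can add a coboundary so that
$$u(a)=p_\alpha(u)\in\mathfrak g^a . \tag{2.2}$$
We then say that the cocycle is *in the torus gauge along* $\alpha$. If $p_\alpha(u)=0$, then every smooth class function of $\rho(a)$ has derivative zero in the direction $u$.

For $\eta\in\mathfrak g^a$ the *twist class* $\tau_\alpha(\eta)\in H^1(\rho)$ is the derivative of $s\mapsto\rho^{\exp(s\eta)}$ at $s=0$. Poincaré duality gives (cf. [Go2])
$$\omega(\tau_\alpha(\eta),u)=\pm\langle\eta,p_\alpha(u)\rangle . \tag{2.3}$$

### 2.3 The main results

Let $N\le\Gamma$. A sequence $(f_n)$ in $L^2(X,\mu)$ is *almost $N$-invariant* if $\|f_n\circ\varphi-f_n\|_2\to0$ for each $\varphi\in N$. The action of $N$ is *strongly ergodic* if $\mu(A_n)(1-\mu(A_n))\to0$ whenever the sequence $(1_{A_n})$ is almost $N$-invariant. This implies ergodicity. The action has a *spectral gap* if there is no almost invariant sequence of unit vectors with mean zero.

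**Theorem 2.1.** *Let $N\le\Gamma$ be an infinite subgroup whose normalizer has finite index in $\Gamma$. Then the action of $N$ on $(X,\mu)$ is strongly ergodic and weakly mixing.*

**Theorem 2.2.** *Assume that every simple ideal of $\mathfrak g$ is isomorphic to $\mathfrak{su}(2)$ or has dimension less than $g$. Then the action of $\Gamma$ on $(X,\mu)$ has a spectral gap.*

**Remark 2.3.** Theorem 2.1 applies to every term of the Johnson filtration, and to the normal subgroups of [DGO] whose nontrivial elements are all pseudo-Anosov. Semisimplicity cannot be dropped, since the Torelli group acts trivially when $G$ is a torus.

Theorem 2.2 covers $SU(2)$ and $SO(3)$ for all $g\ge2$, and $SU(n)$ for $g\ge n^2$. By [Ro], $\mu$ is then the only $\Gamma$-invariant mean on $L^\infty(X,\mu)$.

## 3 Invariant measures on the space of directions

### 3.1 Basic definitions

**Definition 3.1.** The *space of directions* is
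$$\mathcal P:=\{(\rho,[u])\mid \rho\in R,\ 0\ne u\in H^1(\rho)\}/G,$$
where $[u]$ is the real line spanned by $u$. It is a standard Borel space on which $\Gamma$ acts.

The part $\mathcal P^\circ$ lying over $X^\circ$ is the projectivized tangent bundle of $X^\circ$. Using $\omega$ we identify it, equivariantly, with the projectivized cotangent bundle.

### 3.2 Two propositions

**Proposition 3.2.** *Let $\alpha$ be a curve and $m\ge1$. Every finite $D_\alpha^m$-invariant measure on $\mathcal P$ is concentrated on the set $\{p_\alpha(u)=0\}$.*

*Proof.* Let $p:=p_\alpha(u)\ne0$, and write $(\rho_k,u_k):=D_\alpha^k(\rho,u)$. Choose the cocycle $u$ as in Eq. (2.2), and regard $(\rho,u)$ as a homomorphism $\pi\to G\ltimes\mathfrak g$. It sends $a^k$ to
$$(\rho(a)^k,\,kp)=(1,kp)\cdot(\rho(a)^k,0),$$
and both factors commute with the image of $a$.

Regluing with the second factor gives a homomorphism $(\rho_k,w_k)$. This factor fixes the origin of $\mathfrak g$, so $\|w_k\|$ is bounded in $k$. Moreover $w_k(a)=p$. Regluing further with the first factor gives
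$$u_k=w_k+k\,\tau_\alpha(p)\quad\text{in }H^1(\rho_k). \tag{3.1}$$
By Eq. (2.3) we have $|\omega(\tau_\alpha(p),w_k)|=|p|^2$ in $H^1(\rho_k)$. So Eq. (2.1) bounds the norm of $\tau_\alpha(p)$ from below, uniformly in $k$. Hence $\|u_k\|\to\infty$, while $|p_\alpha(u_k)|=|p|$.

Thus the Borel function $|p_\alpha(u)|/\|u\|$ on $\mathcal P$ tends to zero along every forward orbit of $D_\alpha$. By Poincaré recurrence it vanishes almost everywhere. $\square$

**Proposition 3.3.** *Let $N\le\Gamma$. Let $(f_n)$ be almost $N$-invariant and converge weakly to $0$ in $L^2$, and suppose that $|f_n|^2\mu$ converges weakly to a measure $\nu$ on $X$. Then there is an $N$-invariant measure on $\mathcal P^\circ$ which projects to $\nu|_{X^\circ}$.*

*Proof.* Pass to a subsequence which has a microlocal defect measure $\sigma$ on $X^\circ$, cf. (A5). Testing against multiplication operators shows that $\sigma$ projects to $\nu|_{X^\circ}$. For $\varphi\in N$ the sequence $f_n\circ\varphi^{-1}$ has defect measure $\varphi_*\sigma$. It differs from $f_n$ by a sequence tending to zero in $L^2$, so $\varphi_*\sigma=\sigma$. $\square$

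**Remark 3.4.** Excluding invariant projective measures by means of shears is a classical device, going back to Furstenberg. Cantat and Dujardin [CD] use it for automorphisms of projective surfaces. DeWitt and Dolgopyat [DD] obtain spectral estimates on closed manifolds from the dynamics on cotangent directions. Theorem 2.2 is closely related to these works in the case where $X$ is smooth.

## 4 Proof of Theorem 2.1

We fix $N$ as in the theorem, and $m\ge1$ such that the $m$-th power of every element of $\Gamma$ normalizes $N$. Steps 1–3 show that one $N$-orbit of curves detects all tangent vectors at almost every point. Steps 4 and 5 deduce the theorem.

### 4.0 Some preparations

Call a pair of pants $P\subset\Sigma$ *admissible* if its complement is connected. All admissible pairs of pants are equivalent under $\Gamma$, and one of them has $\pi_1P=\langle a_1,a_2\rangle$.

Call a pants decomposition *admissible* if all of its pants are. Such decompositions exist: take as dual graph a cubic graph without loops or cut vertices. Since this graph has first Betti number $g\ge2$, two of its edges can be removed without disconnecting it. By the change of coordinates principle, any two disjoint curves whose union does not separate $\Sigma$ therefore belong to an admissible decomposition.

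**Lemma 4.1.**

*(i) Let $P$ be admissible, let $x,y$ be a free basis of $\pi_1P$, and let $E\subset G\times G$ be Haar null. Then $(\rho(x),\rho(y))\notin E$ for almost every $\rho$.*

*(ii) For almost every $\rho$, the holonomy of every nonseparating curve generates a dense subgroup of a maximal torus.*

*Proof.* We first show that $H^0(P,\mathfrak g_{\mathrm{Ad}\rho})=0$ for almost every $\rho$. The component $R$ is specified by the value $z$ of $\prod_i[a_i,b_i]$ on lifts to the universal cover $\tilde G$, cf. (A1). Let $\tilde T\subset\tilde G$ be the maximal torus over $T$, which contains $z$, and let $c\in\tilde G$ represent a Coxeter element of $W$. Then $c$ fixes no nonzero vector of $\mathfrak t$, so $t\mapsto[c,t]$ maps $\tilde T$ onto itself.

Choose $t\in\tilde T$ with $[c,t]=z$. Send $a_2$ to $c$, $b_2$ to $t$, $a_1$ to a regular element of $\tilde T$, and all other generators to $1$. This defines a point of $R$ at which $\langle a_1,a_2\rangle$ has no invariant vector in $\mathfrak g$. That condition is open and is expressed by the nonvanishing of an analytic function. As $R^\circ$ is dense and connected, it holds almost everywhere.

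The connected surface $\Sigma\setminus P$ contains another admissible pair of pants. Hence, for almost every $\rho$,
$$H^2(\Sigma,P;\mathfrak g_{\mathrm{Ad}\rho})\cong H_0(\Sigma\setminus P;\mathfrak g_{\mathrm{Ad}\rho})=0 .$$
At such a point the restriction $H^1(\Sigma)\to H^1(P)$ is onto, so $\rho\mapsto(\rho(x),\rho(y))$ is a submersion. This proves (i).

Part (ii) follows because every nonseparating curve is a boundary curve of an admissible $P$, and almost every element of $G$ generates a dense subgroup of a maximal torus. $\square$

### 4.1 Step 1: Expanding a Wilson loop in the torus gauge

Fix an admissible pants decomposition with oriented curves $e_1,\dots,e_d$, where $d=3g-3$. Fix also an oriented curve $\beta$ which intersects $e_1$ essentially. Let $\chi$ be the character of an irreducible representation $V$ of $G$ with regular highest weight $\lambda$.

Let $\rho$ be as in Lemma 4.1 (ii). Choose a frame at one point of each $e_j$ in which the holonomy of $e_j$ is an element $\exp\theta_j$ of $T$. For $t=(t_1,\dots,t_d)\in T^d$ let $\rho^t$ be obtained by regluing along each $e_j$ with $t_j$. Then
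$$\chi(\rho^t(\beta))=\sum_{\nu=(\nu_1,\dots,\nu_d)}c_\nu\;t_1^{\nu_1}\cdots t_d^{\nu_d}, \tag{4.1}$$
a finite sum over tuples of weights. We write $(\exp\theta)^{\nu_j}=e^{2\pi i\langle\nu_j,\theta\rangle}$.

**Lemma 4.2.** *For almost every $\rho$, the weights $\nu_1$ which occur in Eq. (4.1) with $c_\nu\ne0$ span $\mathfrak t^*$.*

*Proof.* Put $\beta$ in minimal position with respect to the $e_j$. Suppose it crosses $e_j$ positively $r_j$ times and negatively $s_j$ times, so that $r_1+s_1>0$. Then
$$\chi(\rho^t(\beta))=\mathrm{Tr}_V\bigl(t_{j_1}^{\pm1}h_1\,t_{j_2}^{\pm1}h_2\cdots t_{j_n}^{\pm1}h_n\bigr), \tag{4.2}$$
where the $h_i$ are the holonomies, in the chosen frames, of the arcs into which $\beta$ is cut.

Each of these arcs is simple and essential in a pair of pants $P$. So it either joins two different boundary curves, or it starts and ends on one boundary curve and runs once around another. Take these two boundary curves as the basis $x,y$ of $\pi_1P$, and write
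$$\rho(x)=k_x\exp(\theta_x)k_x^{-1},\qquad \rho(y)=k_y\exp(\theta_y)k_y^{-1}$$
in accordance with the chosen frames. Up to factors in $T$ on both sides, $h_i$ equals $k_x^{-1}k_y$ in the first case and $k_x^{-1}\rho(y)^{\pm1}k_x$ in the second.

Since $V$ is irreducible, a matrix coefficient between two nonzero vectors is a nonzero analytic function on $G$. By Weyl's integration formula and Lemma 4.1 (i), for almost every $\rho$ all matrix coefficients of all $h_i$ between extremal weight vectors are therefore nonzero.

Now expand each factor $t_j^{\pm1}$ in Eq. (4.2) into weight projections. Let $w_0\in W$ be the longest element. For $w\in W$ consider the frequency
$$\nu_j=w(r_j\lambda-s_jw_0\lambda),\qquad j=1,\dots,d.$$
Pairing with a vector in the interior of the chamber of $w\lambda$ shows that it arises in exactly one way: one must choose the weight $w\lambda$ at each positive crossing and $ww_0\lambda$ at each negative crossing. These weight spaces are lines. Hence $c_\nu$ is a product of extremal matrix coefficients, and it is nonzero.

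Finally, $r_1\lambda-s_1w_0\lambda$ is regular and dominant. As $G$ is semisimple, its $W$-orbit spans $\mathfrak t^*$. $\square$

### 4.2 Step 2: From one orbit of curves to all curves

For a nonseparating curve $\alpha$ we set
$$K_\alpha(\rho):=\{u\in H^1(\rho)\mid p_{\beta}(u)=0\text{ for all }\beta\in N\alpha\}.$$

**Lemma 4.3.** *For almost every $\rho$ the space $K_\alpha(\rho)$ does not depend on $\alpha$.*

*Proof.* By (A4) it is enough to show $K_\alpha\subset K_\gamma$ almost everywhere when $\alpha$ and $\gamma$ are disjoint and their union does not separate. Choose an admissible decomposition with $e_1=\gamma$ and $e_2=\alpha$. By (A3), $N$ contains a pseudo-Anosov element, so some $\beta\in N\alpha$ intersects $\gamma$ essentially.

For $k\in(m\mathbb Z)^d$ the multitwist $D^k:=\prod_jD_{e_j}^{k_j}$ normalizes $N$ and fixes $\alpha$. It therefore preserves the set $N\alpha$.

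Let $\rho\in R^\circ$ satisfy Lemmas 4.1 (ii) and 4.2, and let $u\in K_\alpha(\rho)$. Choose a smooth path through $\rho$ with tangent vector $u$. The holonomies of the $e_j$ are regular, so the frames of Step 1 can be chosen smoothly along this path. Denoting derivatives by a dot, we have $\dot\theta_j=p_{e_j}(u)$.

The function $\chi(\rho^t(\beta))$ with $t_j=\exp(k_j\theta_j)$ is the Wilson loop of a curve in $N\alpha$. Its derivative along the path thus vanishes. By Eq. (4.1),
$$\sum_\nu\Bigl(\dot c_\nu+2\pi i\,c_\nu\sum_jk_j\langle\nu_j,\dot\theta_j\rangle\Bigr)\prod_je^{2\pi ik_j\langle\nu_j,\theta_j\rangle}=0\qquad\forall k\in(m\mathbb Z)^d. \tag{4.3}$$
Each $\exp(m\theta_j)$ generates a dense subgroup of $T$. So different tuples $\nu$ give different characters of $(m\mathbb Z)^d$ in Eq. (4.3). Distinct characters are linearly independent over the polynomials in $k$. It follows that $c_\nu\langle\nu_1,\dot\theta_1\rangle=0$ for all $\nu$, and Lemma 4.2 gives $p_\gamma(u)=\dot\theta_1=0$.

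Thus $p_\gamma$ vanishes on $K_\alpha$ almost everywhere. The family $K_\alpha$ is $N$-equivariant and $N$ is countable, so the same holds for every curve in $N\gamma$. $\square$

**Remark 4.4.** Bridgeman, Canary and Labourie [BCL] use powers of Dehn twists in a similar way to recover eigenvector data from simple curves, in the setting of Hitchin representations.

### 4.3 Step 3: The twist classes span

**Lemma 4.5.** *For almost every $\rho$, the twist classes of the nonseparating curves span $H^1(\rho)$.*

*Proof.* By (A2) almost every $\Gamma$-orbit is dense in $X$. Fix $\rho\in R^\circ$ which has a dense orbit and satisfies Lemma 4.1 (ii).

Let $\mathbf G$ be the complexification of $G$. Let $\mathbf G'\subset\mathbf G$ be the Zariski open set of elements whose centralizer is a maximal torus. These centralizers form a smooth algebraic family over $\mathbf G'$ with irreducible fibers. Choose a periodic sequence $\alpha_1,\alpha_2,\dots$ of nonseparating curves whose Dehn twists generate $\Gamma$, and representatives $x_k\in\pi$ of the $\alpha_k$.

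We define varieties $Z_k$ and morphisms $\Psi_k:Z_k\to\mathrm{Hom}(\pi,\mathbf G)$ inductively. Let $Z_0$ be a point with image $\rho$, and set
$$Z_k:=\{(y,t)\mid y\in Z_{k-1},\ \Psi_{k-1}(y)(x_k)\in\mathbf G',\ t\text{ centralizes }\Psi_{k-1}(y)(x_k)\},$$
$$\Psi_k(y,t):=\Psi_{k-1}(y)^t\quad(\text{regluing along }\alpha_k).$$

Call a point of $Z_k$ *integral* if each of its coordinates $t$ is an integer power of the element it is required to centralize. The image of an integral point lies over the $\Gamma$-orbit of $\rho$. It therefore sends each $x_j$ to an element of $\mathbf G'$ whose powers are Zariski dense in its centralizer. By induction, $Z_k$ is nonempty, smooth and irreducible, and its integral points are Zariski dense.

Let $Y_k$ be the Zariski closure of the set of $\mathbf G$-conjugates of $\Psi_k(Z_k)$. It is irreducible, and taking $t=1$ shows $Y_{k-1}\subset Y_k$. So the sequence $(Y_k)$ is eventually constant. For large $k$, $Y_k$ then contains all representations lying over the orbit of $\rho$, and hence contains $R$. Since $R^\circ$ is totally real in $\mathbf G^{2g}$,
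$$\dim_{\mathbb C}Y_k\ge\dim_{\mathbb R}R^\circ=\dim_{\mathbb R}Z^1(\pi,\mathfrak g_{\mathrm{Ad}\rho}).$$

The differential of the dominant map $\mathbf G\times Z_k\to Y_k$ has rank $\dim Y_k$ on a nonempty Zariski open set. By equivariance and density, this set contains a point $(1,y)$ with $y$ integral.

We compute the image of the differential at this point. The factor $\mathbf G$ contributes coboundaries. The tangent space of $Z_k$ at $y$ is spanned by vectors of the following kind: vary the $j$-th coordinate within its torus, and let each later coordinate remain the same integer power of the element it centralizes. The image of such a vector is a complex twist cocycle of $\alpha_j$, transported by a mapping class. It is thus a complex twist cocycle of a nonseparating curve.

Consequently the twist classes span $H^1(\Psi_k(y))$. This representation lies over the orbit of $\rho$, so they also span $H^1(\rho)$. $\square$

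Combining Lemmas 4.3 and 4.5 with Eq. (2.3), we obtain for every nonseparating curve $\alpha$
$$K_\alpha(\rho)=0\qquad\text{for almost every }\rho. \tag{4.4}$$

### 4.4 Step 4: Compactness of almost invariant sequences

**Lemma 4.6.** *Every almost $N$-invariant sequence $(f_n)$ with $|f_n|\le1$ has a subsequence which converges in $L^2$.*

*Proof.* Pass to a subsequence with a weak limit. This limit is $N$-invariant. After subtracting it we may assume that $f_n\to0$ weakly, that $|f_n|\le2$, and that $|f_n|^2\mu$ converges to a measure $\nu\le4\mu$. We must show that $\nu=0$.

Proposition 3.3 gives an $N$-invariant measure $\sigma$ on $\mathcal P^\circ$ projecting to $\nu$. Fix a nonseparating curve $\alpha$ and set
$$\sigma_n:=\frac1n\sum_{k=0}^{n-1}(D_\alpha^{mk})_*\sigma .$$
Since $D_\alpha^m$ normalizes $N$, each $\sigma_n$ is $N$-invariant. Its projection to $X^\circ$ is at most $4\mu$, and the fibers of $\mathcal P^\circ$ are compact, so the sequence is tight.

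Let $\sigma'$ be a limit point. It has the same mass as $\nu$, its projection is at most $4\mu$, and it is invariant under both $N$ and $D_\alpha^m$.

By Proposition 3.2, $\sigma'$ is concentrated on $\{p_\alpha(u)=0\}$. By $N$-invariance it is then concentrated on $\{u\in K_\alpha(\rho)\}$. According to Eq. (4.4) this set lies over a $\mu$-null set. Hence $\sigma'=0$, and so $\nu=0$. $\square$

### 4.5 Step 5: Conclusion

The $\sigma$-algebra of $N$-invariant sets has an atom. Otherwise it would carry a sequence of Rademacher functions, contradicting Lemma 4.6. The atoms of largest measure are finite in number and are permuted by the normalizer of $N$. One of them is therefore invariant under a finite index subgroup of $\Gamma$.

Applying (A2) to $G\times G$ shows that $\Gamma$ is ergodic on $X\times X$. So $\Gamma$ is weakly mixing on $X$, and its finite index subgroups are ergodic. The atom thus has full measure, and $N$ is ergodic.

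Now let $(1_{A_n})$ be almost $N$-invariant. By Lemma 4.6 every subsequence has a further subsequence converging to an $N$-invariant indicator function, that is, to $0$ or to $1$. This is strong ergodicity.

Finally, the result applied to $G\times G$ shows that $N$ is ergodic on $X\times X$. This is weak mixing. $\square$

## 5 Proof of Theorem 2.2

Here an almost invariant sequence may concentrate on a null set, and in particular on the singular set of $X$. So we have to consider all points of $\mathcal P$.

### 5.1 Step 1: Reduction to the space of directions

**Lemma 5.1.** *If the action of $\Gamma$ has no spectral gap, then $\mathcal P$ carries a $\Gamma$-invariant probability measure.*

*Proof.* Let $(f_n)$ be an almost invariant sequence of unit vectors with mean zero. By ergodicity it converges weakly to $0$. We may assume that $|f_n|^2\mu$ converges to a probability measure $\nu$ on the compact space $X$. If $\nu(X^\circ)>0$, the claim follows from Proposition 3.3. So assume $\nu(X^\circ)=0$.

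Let $F$ be the free group on the generators of $\pi$, and let $r\in F$ be the surface relator. Then $R\subset\mathrm{Hom}(F,G)=G^{2g}$. Every mapping class lifts to an automorphism of $F$ fixing $r$, and these lifts act on $G^{2g}$ by $G$-equivariant diffeomorphisms. We replace all measures by their $G$-invariant lifts to $R$.

The conjugation action on $G^{2g}$ has finitely many orbit types. So there is a closed subgroup $H$, larger than the center, such that the set $M$ of points with stabilizer conjugate to $H$ has $\nu(M)>0$. The set $M$ is a closed submanifold of the open set $U:=G^{2g}\setminus(\overline M\setminus M)$, and it is disjoint from $R^\circ$.

Let $\hat U\to U$ be the spherical blow-up along $M$. This map is proper, and the lifts of mapping classes act on $\hat U$. The measures $|f_n|^2\mu$ live on $R^\circ\subset\hat U$ and are asymptotically invariant in total variation. A vague limit point of these measures is therefore invariant. Its restriction $\sigma$ to the normal sphere bundle of $M$ has mass $\nu(M)>0$. Moreover, $\sigma$ is concentrated on normal directions which are limits of points of $R$.

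It remains to identify such directions with points of $\mathcal P$. Let $\rho\in M$ have stabilizer $H$. Let $\mathfrak c:=\mathfrak g^H$, which is the Lie algebra of the centralizer of $H$. That centralizer contains $\rho(F)$, so $\mathfrak g=\mathfrak c\oplus\mathfrak c^\perp$ as $F$-modules. We have
$$T_\rho M=Z^1(F,\mathfrak c)+B^1(F,\mathfrak g),$$
so the normal space of $M$ at $\rho$ is $H^1(F,\mathfrak c^\perp)$.

Consider points of $R$ converging to a normal direction $u$ at $\rho\in M\cap R$. After conjugation they have the form $\exp(\epsilon_nu_n)\rho_n$, generator by generator. Here $\epsilon_n\to0$, the points $\rho_n\to\rho$ have stabilizer $H$, and the unit normal vectors $u_n\to u$ take values in $\mathfrak c^\perp$. Evaluating on $r$ gives
$$1=\exp\bigl(\epsilon_nu_n(r)+O(\epsilon_n^2)\bigr)\,\rho_n(r).$$
Since $\log\rho_n(r)\in\mathfrak c$ and $u_n(r)\in\mathfrak c^\perp$, it follows that $u(r)=0$.

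Thus $u$ defines a nonzero class in $H^1(\pi,\mathfrak c^\perp)\subset H^1(\rho)$. This assignment is equivariant. The normalized image of $\sigma$ is the required measure. $\square$

From now on we suppose that $\sigma$ is a $\Gamma$-invariant probability measure on $\mathcal P$. We show that, for $\sigma$-almost every $(\rho,[u])$, the component of $u$ in every simple ideal of $\mathfrak g$ vanishes. This contradicts $u\ne0$ and proves the theorem.

### 5.2 Step 2: Ideals isomorphic to $\mathfrak{su}(2)$

By Proposition 3.2, $\sigma$-almost surely $p_\alpha(u)=0$ for all curves $\alpha$, separating or not. So the following lemma suffices.

**Lemma 5.2.** *Let $\rho:\pi\to SO(3)$ be any representation and let $u\in H^1(\pi,\mathfrak{su}(2)_\rho)$. If $p_\alpha(u)=0$ for all curves $\alpha$, then $u=0$.*

*Proof.* Lift $\rho$ to $\tilde\rho:F\to SU(2)$, where $F$ is viewed as the fundamental group of $\Sigma$ with a disc removed.

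Suppose first that $\tilde\rho$ is irreducible. The trace of each simple loop in this surface has derivative zero in the direction $u$. By (A6), $u$ vanishes in $H^1(F)$, and hence in $H^1(\pi)$.

Otherwise $\mathfrak{su}(2)=\mathbb R\oplus\mathbb C_\psi$ for a unitary character $\psi$ of $\pi$, and we can treat the summands separately. On a summand with trivial action, $u$ is a homomorphism vanishing on the standard generators, so it is zero.

Suppose that $\psi\ne1$, and let $\hat\rho$ be the affine action of $\pi$ on $\mathbb C$ defined by $\psi$ and $u$. Choose a nonseparating simple loop $a$ with $\psi(a)\ne1$. Then $\hat\rho(a)$ has a unique fixed point.

Let $b$ be any simple loop which crosses $a$ once, at the base point. The commutator $[a,b]$ represents a separating curve and $\psi([a,b])=1$. The hypothesis therefore gives $u([a,b])=0$. So $\hat\rho(b)$ commutes with $\hat\rho(a)$ and fixes the same point. These loops $b$, together with $a$, generate $\pi$. Hence $\hat\rho$ has a global fixed point, and $u=0$. $\square$

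### 5.3 Step 3: Ideals of dimension less than $g$

Let $\mathfrak h$ be a simple ideal of dimension $n<g$. In particular $g\ge4$. This step does not use the torus gauge. It combines Forni's variational formula [Fo] with a vector bundle argument of Landesman and Litt [LL].

For a point $S$ of Teichmüller space let $\|u\|_S$ be the Hodge norm, that is, the least $L^2$-norm of a twisted $1$-form representing $u$. Fix a point $S_0$ and set
$$\Phi(S):=\int_{\mathcal P}\log\frac{\|u\|_S}{\|u\|_{S_0}}\,d\sigma .$$
The integrand is continuous in $S$, locally uniformly in $(\rho,[u])$. It is plurisubharmonic by (A7). So $\Phi$ is continuous and plurisubharmonic.

Since $\sigma$ is invariant, $\Phi\circ\varphi-\Phi$ is constant for each $\varphi\in\Gamma$. These constants define a homomorphism $\Gamma\to\mathbb R$, which vanishes by (A4). So $\Phi$ descends to the moduli space of Riemann surfaces. By (A8) (i) and the maximum principle it is constant.

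It follows that, on each holomorphic disc through $S_0$, the subharmonic function $\log\|u\|_S$ is harmonic for $\sigma$-almost every $u$. We apply this to finitely many discs whose tangent directions at $S_0$ form a basis.

Write $u=s+\bar s$, where $s$ is a holomorphic $1$-form on $S_0$ with values in the flat bundle $\mathfrak g_{\mathbb C}$. By (A7), the quadratic differential $\langle s,s'\rangle$ vanishes for every such form $s'$.

Let $E$ be the holomorphic bundle associated with $\mathfrak h_{\mathbb C}$, and let $\Omega$ be the canonical bundle of $S_0$. Since $E$ is flat unitary, it is semistable of degree $0$. Suppose that the $\mathfrak h$-component of $s$ is nonzero. Then the kernel $E'$ of
$$\langle s,\cdot\rangle:\ \Omega\otimes E\to\Omega^{\otimes2}$$
has rank $n-1$ and contains all global sections of $\Omega\otimes E$. By Riemann–Roch, $h^0(E')\ge n(g-1)$.

On the other hand, the Harder–Narasimhan quotients of $E'$ have slope at most $2g-2$. So (A8) (ii) gives $h^0(E')\le g(n-1)$. The two inequalities force $g\le n$, a contradiction. Hence the $\mathfrak h$-component of $u$ vanishes, and Theorem 2.2 is proven. $\square$

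## 6 Discussion & Outlook

Theorem 2.1 answers the ergodicity question for normal subgroups completely. Its proof needs information only at generic representations. Two related questions remain open.

- We have not proven a spectral gap when $G$ has a simple factor of rank at least $2$ and dimension at least $g$. Lemma 5.2 does not extend to arbitrary groups, because lifts of simple loops need not span the homology of a finite cover [KS]. Moreover, a finite orbit in the cohomology of a finite cover gives an invariant measure on $\mathcal P$ for suitable $G$, and such orbits exist in genus $2$ [Ma]. The criterion of Lemma 5.1 therefore cannot settle every case.
- We say nothing about a single pseudo-Anosov element. For the one-holed torus such an element can fail to be ergodic [Br].

## A Appendix: Results quoted from the literature

**(A1)** [AB, Go1, Ra, Fa]. The components of $\mathrm{Hom}(\pi,G)$ correspond to the elements $z\in\pi_1(G)\subset\tilde G$, where $z$ is the value of $\prod_i[a_i,b_i]$ on lifts to $\tilde G$. In each component, $R^\circ$ is open, dense and connected, and it is a real analytic manifold with tangent spaces $Z^1(\pi,\mathfrak g_{\mathrm{Ad}\rho})$. The form $\omega$ makes $X^\circ$ a symplectic manifold of finite volume, and $\Gamma$ preserves $\omega$.

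**(A2)** [PX]. For every compact connected Lie group $G$, the group $\Gamma$ acts ergodically on each component of $\mathrm{Hom}(\pi,G)/G$.

**(A3)** [Iv]. An infinite subgroup of $\Gamma$ either contains a pseudo-Anosov element or has a nonempty canonical reduction system. In the second case its normalizer preserves a multicurve, and so has infinite index.

**(A4)** [Har, FaM]. For $g\ge2$, any two nonseparating curves are joined by a finite sequence of curves in which consecutive terms are disjoint and have nonseparating union. The group $\Gamma$ is generated by finitely many Dehn twists along nonseparating curves and has finite abelianization.

**(A5)** [Ge, Ta]. Let $f_n\to0$ weakly in $L^2$ of a manifold with a smooth positive density. Along a subsequence there is a positive Radon measure $\sigma$ on the cosphere bundle such that $\langle Qf_n,f_n\rangle$ converges to the $\sigma$-integral of the principal symbol of $Q$. This holds for every classical pseudodifferential operator $Q$ of order $0$ with compactly supported kernel. Since principal symbols transform naturally, so does $\sigma$ under diffeomorphisms preserving the density.

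**(A6)** [GX]. The coordinate ring of the $SL_2(\mathbb C)$-character variety of a compact oriented surface is generated by traces of simple loops. For a free group $F$, this variety is smooth at each irreducible representation, with tangent space $H^1(F,\mathfrak{sl}_2)$.

**(A7)** [Fo, LL]. The first cohomology of an orthogonal local system on $\Sigma$ forms a polarized real variation of Hodge structure of weight one over Teichmüller space. Consider a holomorphic disc whose tangent vector is the Beltrami differential $\kappa$. The derivative of the period map along it is, up to a nonzero constant, the symmetric form $B(s,s')=\int\kappa\,\langle s,s'\rangle$. For a flat real class $u=s+\bar s$, and with $B$ suitably normalized,
$$\partial\bar\partial\log\|u\|^2=\frac{2\|B(s,\cdot)\|^2}{\|s\|^2}-\frac{|B(s,s)|^2}{\|s\|^4}\ \ge\ \frac{\|B(s,\cdot)\|^2}{\|s\|^2}.$$
This is an identity on Siegel space, so it does not depend on the local system. It follows from the expansion $\|s\|^2+2\,\mathrm{Re}\,A(s,s)+2\|A(s,\cdot)\|^2+O(\|A\|^3)$ of the Hodge norm in the bounded coordinate $A$.

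**(A8)** (i) [HM]. For $g\ge3$, any two points of the moduli space of genus $g$ Riemann surfaces lie on a complete algebraic curve contained in it.

(ii) [BGN]. A semistable bundle $E$ of slope in $[0,2g-2]$ satisfies $h^0(E)\le\frac12\deg E+\mathrm{rk}\,E$. A semistable bundle of negative slope has no nonzero sections.
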